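\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}

\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}

\title{Boundedness in the plane Jacobian problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the plane Jacobian conjecture becomes a finite problem once the topological degree is bounded. A non-invertible polynomial map $\A^2\to\A^2$ with non-zero constant Jacobian and topological degree $d$ factors through a primitive finite cover of the target. We prove that, in suitable polynomial coordinates, the branch curve of this cover has degree at most $30d^8$. Thus only finitely many topological types of such covers can occur for each $d$.

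As an application, we give an algorithm which, on input $d$, either proves the conjecture for all maps of topological degree at most $d$ or produces a counterexample.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

All varieties are defined over $\C$. A \emph{Keller map} is a polynomial map $F=(P,Q)\colon \A^2\to\A^2$ whose Jacobian is a non-zero constant. We put $K=\C(x,y)$ and $K_0=\C(P,Q)$.\\

The plane Jacobian conjecture predicts that every Keller map is an automorphism. There are two natural ways to measure the size of such a map. One is the \emph{algebraic degree} $\max\{\deg P,\deg Q\}$. Maps of a given algebraic degree depend on finitely many parameters, so for them the conjecture can in principle be checked by elimination. Moh verified it up to algebraic degree $100$ \cite{Moh}.

The other is the \emph{topological degree} $d=[K:K_0]$, which does not depend on the choice of coordinates. The conjecture holds for $d=1$ by Keller \cite{Keller}, and for Galois extensions, in particular for $d=2$, by Campbell \cite{Campbell}. It holds for $d=3$ by Orevkov \cite{Orevkov}, for $d=4$ by Domrina and Orevkov \cite{DO}, \cite{Domrina}, and for $d=5$ by \.Zo\l\k{a}dek \cite{Zoladek}. The last three cases are settled by a detailed study of the possible configurations at infinity. Candidate configurations of higher degree were constructed by Borisov \cite{Borisov}.

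In contrast with the algebraic degree, it is not clear that fixing $d$ leaves a finite problem. The number of sheets of a cover of the plane puts no restriction on the degree of its branch curve. For a Keller map, a formula of Orevkov bounds the number of components of this curve, but it does not see the nodes. We are not aware of an earlier finiteness statement valid for all $d$, and our aim is to prove one. The conjecture itself is not decided here.\\

\textbf{\textsf{Boundedness of branch curves.}}
Call a field $K_1$ with $K_0\subsetneq K_1\subseteq K$ \emph{minimal} if no field lies strictly between $K_0$ and $K_1$. Such a field exists whenever $d\ge 2$.

\begin{thm}\label{t-branch}
Let $d\ge 2$ be a natural number. Assume that
\begin{itemize}
\item $F$ is a Keller map of topological degree $d$,
\item $K_1$ is a minimal intermediate field,
\item $Y_1\to \A^2$ is the normalisation of the target of $F$ in $K_1$, and
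\item $B\subset \A^2$ is the reduced branch curve of $Y_1\to\A^2$.
\end{itemize}
Then there is an automorphism $\psi$ of $\A^2$ such that $\deg\psi(B)\le 30d^8$.
\end{thm}

When $d$ is prime we have $K_1=K$, and the theorem applies to $F$ itself.

\begin{cor}\label{c-genus}
Let $F$ be a Keller map of topological degree $d\ge2$ such that no field lies strictly between $K_0$ and $K$. After composing $F$ with an automorphism of the target, the inverse image of a general line has geometric genus at most $15d^9$.
\end{cor}

\begin{cor}\label{c-types}
For fixed $d$, the covers $Y_1\to\A^2$ in Theorem \ref{t-branch} fall into finitely many classes up to homeomorphisms of source and target.
\end{cor}

\textbf{\textsf{Keller maps of bounded algebraic degree.}}
Every cover which occurs in Theorem \ref{t-branch} already occurs for a map of controlled algebraic degree.

\begin{thm}\label{t-companion}
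The procedure in \ref{ss-procedure} terminates for every $d\ge 2$, and its output $D(d)$ has the following property. Assume that
\begin{itemize}
\item $F$ is a Keller map of topological degree between $2$ and $d$, and
\item $Y_1\to\A^2$ is the normalisation of the target in a minimal intermediate field.
\end{itemize}
Then there are an \'etale morphism $\A^2\to Y_1$ and an automorphism $\psi$ of $\A^2$ such that
$$
\A^2\longrightarrow Y_1\longrightarrow \A^2\overset{\psi}{\longrightarrow}\A^2
$$
is a non-invertible Keller map of algebraic degree at most $D(d)$.
\end{thm}

\begin{cor}\label{c-algorithm}
On input $d\ge2$, the algorithm in \ref{ss-algorithm} terminates. It either certifies that every Keller map of topological degree at most $d$ is an automorphism, or outputs a Keller map which is not an automorphism.
\end{cor}

\textbf{\textsf{Plan of the paper.}}
Section 2 contains background on log discrepancies and plane curves. In Section 3 we construct a compactification on which $F$ has a simple form along each ramification curve. The proof of \ref{t-branch} occupies Section 4, where we also deduce \ref{c-genus} and \ref{c-types}. Section 5 is devoted to \ref{t-companion} and \ref{c-algorithm}, and Section 6 to the limits of these results.\\

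\textbf{\textsf{Sketch of the proof of \ref{t-branch}.}}
Suppose for simplicity that $K_1=K$. All the ramification of $F$ over $\A^2$ takes place along curves $\Lambda$ at infinity in the source. At a general point of $\Lambda$ there is a local deck transformation. Log discrepancies of the form $dP\wedge dQ$ show that, after boundedly many blowups on $\Lambda$, this transformation extends along all of $\Lambda$. In particular $\Lambda^2$ is bounded from below.

On the Galois closure, $\Lambda$ has one pullback for each of the $d$ sheets. If two sheets come together along $\Lambda$, then the corresponding pullbacks share connected components. By the Hodge index theorem they are then close to each other in the N\'eron--Severi space. As the monodromy is primitive, all $d$ pullbacks are close to each other, so their intersection numbers are bounded. These numbers count the singular points of $B$, including the nodes. Finally, a union of polynomial curves with few singularities has small degree in suitable coordinates.

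The use of the Hodge index theorem on a cover to restrict its branch curve goes back to Nori \cite{Nori} and to Kulikov's work on Chisini's conjecture \cite{Kulikov}. The description of the ramification curves in \ref{l-orevkov}, and in the first step of the proof of \ref{p-model}, is due to Orevkov \cite{Orevkov}. The log discrepancies we use are the labels of \cite{Borisov}.

\section{\bf Preliminaries}

We write $X$ for the source and $Z$ for the target of a Keller map $F=(P,Q)$, and view $P,Q$ as coordinates on $Z$. Put $\omega=dP\wedge dQ$.

\subsection{Log discrepancies}\label{ss-ld}
Let $E$ be a prime divisor on a normal model of a finite extension of $K_0$. Its \emph{log discrepancy} is
$$
a(E)=1+\ord_E\omega.
$$
We call $E$ \emph{horizontal} if it dominates a curve in $Z$. The following facts are standard, see \cite[\S2.3 and 5.20]{KM}.

\begin{enumerate}
\item If $E'$ lies over $E$ with ramification index $r$, then $a(E')=r\,a(E)$. In particular, for horizontal $E$, the number $a(E)$ is the ramification index of $E$ over $Z$.

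\item Suppose $\omega=(\text{unit})\,u^{e-1}v^{b-1}du\wedge dv$ in local coordinates at a smooth point, and the centre of $E$ contains this point. Then
$$
a(E)\ge e\ord_Eu+b\ord_Ev.
$$
The exceptional curve of the blowup of the point has log discrepancy $e+b$.

\item If the centre of $E$ on $Z$ is a point $z$, then $a(E)\ge2$, and $\ord_Eg\le a(E)\mult_zg$ for every non-zero $g\in\mathcal O_{Z,z}$.
\end{enumerate}

Let $S$ be a smooth compactification of $X$ with simple normal crossing boundary. The divisor of $\omega$ is supported on the boundary, whose components are rational. So for a boundary component $E$, adjunction reads
\begin{equation}\label{e-adj}
-a(E)E^2=2+\sum_{E'}(a(E')-1),
\end{equation}
where $E'$ runs over the other boundary components meeting $E$.

\subsection{The Hodge index theorem}\label{ss-hodge}
Let $h$ be a nef and numerically non-trivial class on a smooth projective surface. Then the intersection form is negative semi-definite on $h^\perp$. Hence $\sqrt{-\alpha^2}$ is a seminorm on $h^\perp$.

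\subsection{Plane curves}\label{ss-curves}
For a reduced curve $B\subset\A^2$, let $\delta(B)$ be the sum of the $\delta$-invariants of its singular points in $\A^2$. If $B',B''$ have no common component, then
$$
\delta(B'\cup B'')=\delta(B')+\delta(B'')+(B'\cdot B'')_{\A^2}.
$$
Also $2\delta(B)=\sum c(\mathfrak p)$, where $\mathfrak p$ runs over the points of the normalisation of $B$ and $c(\mathfrak p)\ge0$ is the exponent of the conductor. If $g(x,y)$ is a reduced equation of $B$ and $x$ is non-constant on every component, then $c(\mathfrak p)$ is the order of the pole of $dx/g_y$ at $\mathfrak p$.

A \emph{polynomial curve} is an irreducible curve in $\A^2$ whose normalisation is $\A^1$. Let $(p,q)$ be a birational polynomial parametrisation of such a curve $C$. Suppose $\deg p=ak$ and $\deg q=bk$, where $a,b\ge2$ are coprime. By the semigroup theorem of Abhyankar and Moh \cite{Abhyankar}, there are positive integers $r_0=ak$, $r_1=bk$, $r_2,\dots,r_l$ such that
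$$
2\delta(C)=1-r_0+\sum_{i=1}^l\Big(\frac{d_i}{d_{i+1}}-1\Big)r_i,
\qquad d_i=\gcd(r_0,\dots,r_{i-1}).
$$
In particular,
\begin{equation}\label{e-AM}
2\delta(C)>(ab-a-b)k.
\end{equation}

\begin{lem}\label{l-coordinates}
Let $B\subset\A^2$ be a union of $s$ polynomial curves. Then there is an automorphism $\psi$ of $\A^2$ with $\deg\psi(B)\le\max\{6\delta(B),s\}$.
\end{lem}
\begin{proof}
Choose polynomial coordinates $x,y$ in which $\deg B$ is minimal. Each component has one point at infinity. If these points are not all equal, write $B=B'\cup B''$ where $B',B''$ have no common point at infinity. By B\'ezout's theorem $\deg B'\deg B''\le\delta(B)$, so $\deg B\le2\delta(B)$.

Otherwise, after a linear change, each component has a birational parametrisation $(p,q)$ with $\deg p<\deg q$. Let $C$ be the union of the components on which $x$ is non-constant. The others are vertical lines. If $C$ is empty, then $\deg B=s$. If not, then each vertical line meets $C$, so there are at most $\delta(B)-\delta(C)$ of them. Thus it is enough to show $\deg C\le6\delta(C)$.

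The equation of $C$ can be taken monic in $y$. Let $y_1,\dots,y_N$ be its roots, viewed as Puiseux series in $1/x$. A component parametrised by $(p,q)$ contributes $\deg p$ roots, each of degree $\deg q/\deg p>1$. So $\deg C=\sum\deg y_i$. Let $\theta=\max\deg y_i$, and write $\theta=b/a$ in lowest terms. For each component, the coefficients of $x^\theta$ in its roots form one orbit of the group of $a$-th roots of unity, possibly the orbit $\{0\}$.

Suppose at least two orbits occur. Write $C=C'\cup C''$ so that $C',C''$ have no orbit in common, and let $N',N''$ be their numbers of roots. Their resultant has degree $N'N''\theta$. Hence
$$
\deg C\le N\theta\le 2N'N''\theta\le2\delta(C).
$$

Suppose only one orbit occurs. Then all the roots have degree $\theta$. If $a=1$, they have a common leading term $cx^\theta$, and replacing $y$ with $y-cx^\theta$ decreases $\deg B$, which is impossible. So $b>a\ge2$, and then $ab-a-b\ge b/3$. By \eqref{e-AM}, each component has degree at most $6$ times its $\delta$-invariant. Summing gives $\deg C\le6\delta(C)$.
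\end{proof}

\section{\bf Geometry of dicritical curves}

In this section $F\colon X\to Z$ is a Keller map of topological degree $d$.

\subsection{Dicritical curves}\label{ss-dicritical}
Let $f\colon Y\to Z$ be the normalisation of $Z$ in $K$. By Zariski's main theorem, $X$ is an open subset of $Y$. As $X$ is affine, its complement is a union of curves, called the \emph{dicritical curves}. We use the same name and symbol for their birational transforms. For a dicritical curve $\Lambda$ put $e_\Lambda=a(\Lambda)$, and call $\Lambda$ \emph{ramified} if $e_\Lambda\ge2$. Let $m(y)$ be the local degree of $f$ at a point $y\in Y$.

After a linear change of coordinates on $Z$, we assume from now on that $P$ is non-constant on every dicritical curve. Let $\overline X\to\PP^2$ be the minimal resolution of the rational function $P$. All the dicritical curves appear on $\overline X$. Let $\widehat X\to\overline X$ be the minimal resolution of the map to $\PP^2$ given by $F$. The boundaries of both surfaces are trees of smooth rational curves with simple normal crossings. We write $\ell$ for the birational transform of the line at infinity of $X$.

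\begin{lem}[Orevkov]\label{l-orevkov}
The dicritical curves are disjoint in $Y$. Each is the bijective image of $\Lambda\setminus\{t_\infty\}$, where $\Lambda\simeq\PP^1$ is its birational transform on $\widehat X$ and $t_\infty$ is a point of $\Lambda$. Moreover,
$$
\sum_\Lambda\Big(e_\Lambda+\sum_{t\in\Lambda\setminus\{t_\infty\}}(m(t)-e_\Lambda)\Big)=d-1,
$$
and each $m(t)-e_\Lambda$ is non-negative.
\end{lem}
\begin{proof}
Let $D_\infty\subset\widehat X$ be the inverse image of the line at infinity of $Z$. It contains $\ell$, and it is connected because it supports a nef and big divisor. Every dicritical curve meets $D_\infty$. Since the boundary is a tree, it does so in a single point $t_\infty$. For the same reason, two dicritical curves cannot be joined by boundary curves away from $D_\infty$, and neither can two points of one dicritical curve be joined by other boundary curves. The morphism $\widehat X\setminus D_\infty\to Y$ is proper with connected fibres, so the first two claims follow.

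The function $m$ is upper semi-continuous, equals $1$ on $X$, and equals $e_\Lambda$ at general points of $\Lambda$. Its sum over each fibre of $f$ is $d$. Integrating $m$ over $Y$ with respect to the Euler characteristic therefore gives $d$, and this is the stated formula.
\end{proof}

We call a point $t\in\Lambda\setminus\{t_\infty\}$ \emph{special} if $m(t)>e_\Lambda$.

\begin{prop}\label{p-model}
There is a sequence of blowups $S\to\overline X$ of boundary points such that every ramified dicritical curve $\Lambda\subset S$ satisfies the following, with $e=e_\Lambda$.
\begin{enumerate}
\item $\Lambda^2<0$, and $\Lambda$ meets no other dicritical curve. The functions $P,Q$ are regular at all points of $\Lambda\setminus\{t_\infty\}$.

\item The other boundary components meet $\Lambda$ exactly at $t_\infty$ and at the special points. Let $b(t)$ be the log discrepancy of the other component through $t$, and put $b(t)=1$ if there is none. Then
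$$
1\le b(t_\infty)\le d,\qquad 1\le b(t)\le 2m(t)\ \text{ for } t\ne t_\infty.
$$

\item At each $t\in\Lambda$ there are analytic coordinates $u,v$, with $\Lambda=\{u=0\}$ and with the other boundary component, if any, equal to $\{v=0\}$, such that
$$
R=v^N,\qquad R'=\varphi(v)+v^{b(t)-N}u^e.
$$
Here $R,R'$ are $P,Q$ in some order up to additive constants, $\varphi$ is meromorphic, and $N$ is a non-zero integer. If $t\ne t_\infty$, then $1\le N\le b(t)$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.} We describe the first surface on which $\Lambda$ appears. Let $X_0\to\PP^2$ be obtained by successively blowing up the centres of $\Lambda$. Then $\overline X$ dominates $X_0$. On $X_0$ we have $\Lambda^2=-1$, and the other exceptional curves have self-intersection at most $-2$.

Deleting $\Lambda$ from the boundary tree leaves the connected component containing $\ell$ and at most one other component $T$. If $T$ is non-empty, then it is a chain, and $\Lambda$ meets one of its ends. This follows by induction on the number of blowups. Indeed, blowing up a point lying only on the last exceptional curve makes $T$ empty. Blowing up the point of that curve which leads to $\ell$ adds the curve to the end of $T$. Blowing up the point which leads to $T$ leaves $T$ as it is.

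The polar locus $D_\infty$ is connected, contains $\ell$, and does not contain $\Lambda$. So it contains no component of $T$. Hence $t_\infty$ is the point leading to $\ell$, and $P,Q$ are regular near $(\Lambda\setminus\{t_\infty\})\cup T$. Thus $\widehat X\to X_0$ is an isomorphism over this set, and $T$ is mapped to a point of $Z$. Moreover, $X_0$ is there the minimal resolution of $Y$. So along $\Lambda$, the pair $(Y,\Lambda)$ is log smooth except possibly at the image of $T$, where it is plt by \cite[Theorem 4.15]{KM}.\\

\emph{Step 2.} We show that the boundary components meeting $\Lambda$ on $X_0$ have log discrepancy between $1$ and $e-1$. Let $E$ be the one through $t_\infty$. If $T$ is empty, then $e=a(E)+1$ and we are done.

Otherwise let $a_1,\dots,a_k$ be the log discrepancies along $T$, starting next to $\Lambda$. They are all at least $2$, by \ref{ss-ld}(3). Put $a_0=e$ and $a_{k+1}=1$. By \eqref{e-adj}, $a_{j-1}+a_{j+1}\ge2a_j$ for $1\le j\le k$. Therefore
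$$
a_0-a_1\ge a_1-a_2\ge\dots\ge a_k-a_{k+1}>0.
$$
Since $e=a(E)+a_1$, the claim follows.\\

\emph{Step 3.} We treat $t_\infty$. Let $E$ now be the other boundary component through $t_\infty$ on $\overline X$. If $E$ already appears on $X_0$, then $1\le a(E)\le d$ by Step 2.

Otherwise $E$ arises by blowing up an indeterminacy point of $P$ of the form $\Lambda\cap E'$. By induction $a(E')>0$, so $a(E)=e+a(E')>0$. Over this point there is a curve $\Lambda'$ on which $P$ is non-constant, and $a(\Lambda')\ge a(E)$ by \ref{ss-ld}(2). If $Q$ had a pole of order $k>0$ along $\Lambda'$, then computing $dP\wedge dQ$ at a general point of $\Lambda'$ would give $a(\Lambda')=-k$. So $Q$ has no pole there, and $\Lambda'$ is horizontal. Thus $a(E)\le a(\Lambda')\le d$.

The function $P$ is non-constant on $\Lambda$ and regular away from $t_\infty$, so $P(t_\infty)=\infty$. Since $P\colon\overline X\to\PP^1$ is a morphism, near $t_\infty$ it is a unit times a negative power of an equation of $E$. In particular, $E$ is not dicritical.\\

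\emph{Step 4.} We treat a non-special point $t\neq t_\infty$. Let $z=F(t)$. The map $f$ restricts to a finite map of degree $e$ from a neighbourhood $U\subset Y$ of $t$ onto a small ball around $z$, and this map is \'etale outside $\Lambda$. Let $B_0$ be the image of $\Lambda\cap U$. As the ramification index of $\Lambda$ equals the degree, $f^*B_0=e\Lambda$. Hence
$$
K_U+\Lambda=f^*(K_Z+B_0).
$$
Take a divisor over $U$ lying over the exceptional curve of the blowup of $z$, and let $r$ be its ramification index. Its log discrepancy with respect to the pair $(U,\Lambda)$ is $r(2-\mult_zB_0)$. This is positive because the pair is plt. So $B_0$ is smooth at $z$.

A connected normal cover of a ball branched along a smooth disc has the form $(u,v)\mapsto(u^e,v)$. So $Y$ is smooth at $t$, and $T$ does not pass through $t$, as it contains no $(-1)$-curve. Also, one of $P-P(t)$, $Q-Q(t)$ restricts to a local parameter of $\Lambda$ at $t$.\\

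\emph{Step 5.} We treat a special point $t$ and construct $S$. Let $z=F(t)$ and $\mathfrak a=(P-P(t),Q-Q(t))$. Blow up the point $t$ of $\Lambda$ repeatedly, for as long as $\mathfrak a$ is not invertible there.

Suppose $\mathfrak a$ is not invertible at $t$ at some stage. Then the map to the blowup of $Z$ at $z$ is not defined at $t$. So some divisor $E'$ with centre $t$ dominates the exceptional curve over $z$. Its ramification index $r$ is at most $m(t)$, because its centre on $Y$ is $t$. Thus $a(E')=2r\le2m(t)$. By \ref{ss-ld}(2), the curve created by the next blowup has log discrepancy at most $a(E')$. These log discrepancies are positive and increase by $e$ at each step, so the process stops.

At the end, $\mathfrak a$ is generated at $t$ by one of its two generators, say $R$. The zero locus of $R$ near $t$ is contracted to $z$, so it is the other boundary component through $t$. This component is either a new curve or the end of $T$. In both cases $1\le b(t)\le2m(t)$.

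Let $S$ be the result of doing this at all special points of all ramified dicritical curves. Then (1) and (2) hold.\\

\emph{Step 6.} We prove (3). By Steps 3, 4 and 5, at each $t\in\Lambda$ we can choose coordinates with $R=v^N$. For $t\ne t_\infty$, either $N=b(t)=1$, or $1\le N\le b(t)$ by \ref{ss-ld}(3). Since
$$
\pm dR\wedge dR'=\omega=(\text{unit})\,u^{e-1}v^{b(t)-1}du\wedge dv,
$$
we get $\partial R'/\partial u=(\text{unit})\,u^{e-1}v^{b(t)-N}$. The only possible pole of $R'$ is along $v=0$. Integrating in $u$ gives
$$
R'=\varphi(v)+(\text{unit})\,v^{b(t)-N}u^e,
$$
and we absorb the unit into $u$.
\end{proof}

\subsection{Numerical consequences}
For a ramified dicritical curve $\Lambda$, let $s_\Lambda$ be the sum of the log discrepancies of the other boundary components of $S$ meeting $\Lambda$. At a special point,
$$
m(t)\le(e_\Lambda+1)(m(t)-e_\Lambda)\le\tfrac32e_\Lambda(m(t)-e_\Lambda).
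$$
So \ref{l-orevkov}, \ref{p-model}(2) and \eqref{e-adj} give
\begin{equation}\label{e-s}
s_\Lambda\le d+3e_\Lambda d\le4e_\Lambda d,
\qquad
-e_\Lambda\Lambda^2\le s_\Lambda+1\le2s_\Lambda,
\qquad
\sum_\Lambda e_\Lambda\le d.
\end{equation}

\section{\bf Boundedness of branch curves}

In this section $F,K_1,Y_1,B$ are as in Theorem \ref{t-branch}, and $S$ is as in Proposition \ref{p-model}.

\subsection{The Galois closure}
Let $L$ be the Galois closure of $K/K_0$, with group $G$, and put $\nu=[L:K]$. Let $\Sigma$ and $\Sigma_1$ be the sets of $K_0$-embeddings of $K$ and of $K_1$ into $L$. Restriction gives an equivariant surjection $\Sigma\to\Sigma_1$. We have $|\Sigma|=d$ and $2\le|\Sigma_1|\le d$. As $K_1$ is minimal, $G$ acts primitively on $\Sigma_1$.

Choose a smooth projective $G$-equivariant model $W$ of $L$ such that each $i\in\Sigma$ induces a morphism $p_i\colon W\to S$. These morphisms have degree $\nu$. Every horizontal divisor of $K$ appears on $S$, so $p_i$ contracts no horizontal curve.

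For a horizontal curve $E\subset W$, let $G_E\subset G$ be its inertia group. The size of the orbit $G_E\,i$ is the ramification index of $p_i(E)$ over $Z$. Similarly, for $I\in\Sigma_1$, the curve $E$ lies over a curve $\Gamma(E,I)\subset Y_1$, whose ramification index is $|G_EI|$. Note that $\Gamma(E,J)=\Gamma(E,I)$ when $J\in G_EI$.

\begin{lem}\label{l-orbits}
Let $\Lambda$ be a ramified dicritical curve, let $i\in\Sigma$, and let $C$ be a connected component of $p_i^{-1}\Lambda$. Then the orbit $G_E\,i$ is the same for all horizontal curves $E\subset C$.
\end{lem}
\begin{proof}
Put $e=e_\Lambda$. In the coordinates of \ref{p-model}(3), the maps $(u,v)\mapsto(\zeta u,v)$ with $\zeta^e=1$ preserve $P$ and $Q$. At a general point of $\Lambda$ they are the only local automorphisms which fix $\Lambda$ pointwise and preserve $P,Q$. Therefore they glue to automorphisms $\sigma_\zeta$ of the germ of $S$ along $\Lambda$.

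The maps $\sigma_\zeta\circ p_i$ are defined on a connected neighbourhood of $C$, and they lift the rational map $W\dashrightarrow Z$. Near a general point of $W$, the only lifts are the $p_j$. By analytic continuation, $\sigma_\zeta\circ p_i=p_{j(\zeta)}$ near $C$, where the $j(\zeta)$ are $e$ distinct elements of $\Sigma$.

Let $E\subset C$ be horizontal. It dominates $\Lambda$, and $F$ has local degree $e$ at a general point of $\Lambda$. So at most $e$ of the $p_j$ agree with $p_i$ on $E$. This holds for the $e$ elements $j(\zeta)$, and also for the $e$ elements of $G_E\,i$. Hence $G_E\,i=\{j(\zeta)\}$, which does not depend on $E$.
\end{proof}

\subsection{Pieces}\label{ss-pieces}
Let $h$ be the class of a fibre of $P\colon W\to\PP^1$. It is $G$-invariant, and it is trivial on every curve contracted by some $p_i$. For divisors on $W$ put
$$
\langle\alpha,\beta\rangle=\frac{1}{\nu}\,\alpha\cdot\beta.
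$$
For $\alpha\in h^\perp$ put $\|\alpha\|=\sqrt{-\langle\alpha,\alpha\rangle}$. This is a seminorm, by \ref{ss-hodge}.

Until the end of \ref{p-close}, fix a curve $\Gamma\subset Y_1$ which is ramified over $Z$. Since $F$ is \'etale, every curve of $Y$ over $\Gamma$ is a ramified dicritical curve. Summing over these curves, define
$$
M=M^\Gamma=\sum e_\Lambda\Lambda\ \text{ on } S,
\qquad
\kappa=\kappa_\Gamma=\sum e_\Lambda s_\Lambda.
$$
The curves $\Lambda$ are disjoint, so \eqref{e-s} gives $0<-M^2\le2\kappa$.

Let $M_i=p_i^*M$. If $i$ lies over $I\in\Sigma_1$, then the horizontal part of $M_i$ is
$$
\sum_{\Gamma(E,I)=\Gamma}a(E)E.
$$
The other components of $M_i$ are contracted by $p_i$. Since $b(t)\ge1$ at all points of $\Supp M$, we see from \ref{ss-ld}(2) that \emph{every component $E$ of $M_i$ has coefficient at most $a(E)$}.

A \emph{piece} of $M_i$ is a sum of some of the connected components of $M_i$, with their coefficients. For a piece $\alpha$ we have
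\begin{equation}\label{e-piece}
\langle\alpha,M_i-\alpha\rangle=0,
\qquad
\langle\alpha,\alpha\rangle=\frac1\nu\,(p_i)_*\alpha\cdot M\le0.
\end{equation}
The number $\alpha\cdot h$ depends only on the horizontal part of $\alpha$.

\begin{lem}\label{l-pieces}
Let $\alpha$ be a piece of $M_i$ and $\beta$ a piece of $M_j$. If they have the same horizontal part, then $\|\alpha-\beta\|^2\le2\kappa$.
\end{lem}
\begin{proof}
By assumption $\alpha-\beta\in h^\perp$. A curve contracted by $p_i$ either lies in a connected component of $M_i$ or is disjoint from $M_i$. In both cases $\alpha$ is trivial on it. So if $\beta'$ is the non-horizontal part of $\beta$, then
$$
\alpha\cdot(\beta-\alpha)=\alpha\cdot\beta'.
$$

Let $E$ be a component of $\beta'$ with $\alpha\cdot E\ne0$. Then $C=p_i(E)$ is a non-horizontal curve meeting $M$. So it is a boundary component of $S$ not contained in $M$, and $a(C)>0$. We have
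$$
0\le\alpha\cdot E\le M_i\cdot E=\deg(E/C)\,M\cdot C.
$$
The coefficient of $E$ in $\beta'$ is at most $a(E)=r_E\,a(C)$, where $r_E$ is the ramification index of $p_i$ along $E$. The sum of $r_E\deg(E/C)$ over all $E$ lying over $C$ is $\nu$. Summing over the boundary components $C\not\subset\Supp M$, we obtain
$$
\langle\alpha,\beta-\alpha\rangle\le\sum_Ca(C)\,M\cdot C=\kappa.
$$
By symmetry $\langle\beta,\alpha-\beta\rangle\le\kappa$. Adding the two inequalities proves the lemma.
\end{proof}

\begin{prop}\label{p-close}
For all $i,j\in\Sigma$ we have $\|M_i-M_j\|\le3d^2\sqrt{2\kappa}$.
\end{prop}
\begin{proof}
The number $M_i\cdot h$ is positive and independent of $i$, so $M_i-M_j\in h^\perp$.\\

\emph{Step 1.} We find pieces with a common horizontal part. For distinct $I,J\in\Sigma_1$, let $N_{IJ}$ be the sum of $a(E)E$ over the horizontal curves $E$ such that $\Gamma(E,I)=\Gamma$ and $J\in G_EI$. Then $N_{IJ}=N_{JI}$. By Lemma \ref{l-orbits}, for every $i$ over $I$, the divisor $N_{IJ}$ is the horizontal part of a piece of $M_i$.

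Fix $I$. Since $\Gamma$ is ramified, each horizontal component of $M_i$ appears in $N_{IJ}$ for some $J\neq I$. So we can choose $J$ such that
$$
\theta:=\frac{N_{IJ}\cdot h}{M_i\cdot h}\in\Big[\frac1d,1\Big].
$$

\emph{Step 2.} We compare $M_i$ and $M_j$ for any $i$ over $I$ and $j$ over $J$. Let $\alpha$ and $\beta$ be pieces of $M_i$ and $M_j$ with horizontal part $N_{IJ}$. Then
$$
\alpha-\theta M_i=(1-\theta)\alpha-\theta(M_i-\alpha)
$$
lies in $h^\perp$. Applying \eqref{e-piece} to the pieces $\alpha$ and $M_i-\alpha$, we get
$$
\|\alpha-\theta M_i\|^2\le-\langle\alpha,\alpha\rangle-\langle M_i-\alpha,M_i-\alpha\rangle=-M^2\le2\kappa.
$$
The same holds for $\beta-\theta M_j$. By Lemma \ref{l-pieces} and the triangle inequality, $\theta\|M_i-M_j\|\le3\sqrt{2\kappa}$. Thus
$$
\|M_i-M_j\|\le3d\sqrt{2\kappa}.
$$

\emph{Step 3.} We use primitivity. Step 2 applies equally to every $G$-translate of $\{I,J\}$. These translates are the edges of a graph on $\Sigma_1$. Its connected components form a $G$-invariant partition, so the graph is connected. Any two vertices, equal or not, are joined by a walk with at least one and at most $d$ edges. Lifting the vertices of such a walk to $\Sigma$ and applying Step 2 to each edge finishes the proof.
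\end{proof}

\begin{prop}\label{p-delta}
We have $\delta(B)\le5d^8$.
\end{prop}
\begin{proof}
\emph{Step 1.} We collect all the ramification curves. From now on let $M=\sum_\Gamma M^\Gamma$, where $\Gamma$ runs over the curves of $Y_1$ ramified over $Z$. Let $\mathcal D$ be the set of components of $M$, and let $M_i=p_i^*M$. By \eqref{e-s},
$$
\kappa_\Gamma\le4d\Big(\sum_{\Lambda\text{ over }\Gamma}e_\Lambda\Big)^2,
\qquad
0<-M^2\le8d^3,
\qquad
\sum_{\Lambda\in\mathcal D}s_\Lambda\le4d^2.
$$
So Proposition \ref{p-close} gives $\|M_i-M_j\|\le3d^3\sqrt{8d}$. Therefore
$$
\langle M_i,M_j\rangle=M^2+\tfrac12\|M_i-M_j\|^2\le36d^7.
$$

\emph{Step 2.} We bound the intersection of $M$ with the closure $B'\subset S$ of $F^{-1}B$. Fix $i$, and consider the effective $\Q$-divisor
$$
\Xi=\frac1\nu\,(p_i)_*\sum_{j\in\Sigma}M_j.
$$
By Step 1, $M\cdot\Xi\le36d^8$.

Let $E\subset W$ be a horizontal curve over a component of $B$. Then $G_E$ acts non-trivially on $\Sigma_1$. So $E$ is a component of at least $2$ and at most $d$ of the $M_j$, each time with coefficient $a(E)$. Consequently, the coefficient in $\Xi$ of each component of $B'$ is at least $2$, and that of each $\Lambda\in\mathcal D$ is at most $de_\Lambda$. Hence
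$$
M\cdot\Xi\ge2M\cdot B'+dM^2.
$$
Since $e_\Lambda\ge2$, this gives
$$
\sum_{\Lambda\in\mathcal D}\Lambda\cdot B'\le9d^8+2d^4.
$$

\emph{Step 3.} We compare these intersections with the conductor. Let $g(P,Q)$ be a reduced equation of $B$, and let $\mathfrak p$ be a point of the normalisation of $B$. Choose $\Lambda\in\mathcal D$ and $t\in\Lambda\setminus\{t_\infty\}$ mapping to $\mathfrak p$. Let $k$ be the ramification index at $t$ of the map from $\Lambda$ to the normalisation. By \ref{ss-curves}, the pullback to $\Lambda$ of $dP/g_Q$ has order $k(1-c(\mathfrak p))-1$ at $t$.

In the coordinates of \ref{p-model}(3), write
$$
g=u^ev^{\gamma}\rho,
$$
where $\rho$ is a local equation of $B'$, and $\gamma=0$ if $t$ is not special. Comparing the coefficients of $u^{e-1}$ in the identity $dP\wedge dg=g_Q\,\omega$, we find that the same order equals $b(t)-1-\gamma-(\Lambda\cdot B')_t$. Thus
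$$
k(c(\mathfrak p)-1)=\gamma+(\Lambda\cdot B')_t-b(t).
$$
As $k\ge1$ and $b(t)\ge1$, it follows that
$$
c(\mathfrak p)\le\gamma+(\Lambda\cdot B')_t.
$$

\emph{Step 4.} We bound $\gamma$ and conclude. Let $z=F(t)$. By \ref{p-model}(2) and (3), the branch of $B$ given by $\mathfrak p$ has multiplicity at most $N\le2m(t)$. Different branches at $z$ come from different points of $f^{-1}(z)$, and the local degrees at the points of $f^{-1}(z)$ add up to $d$. So $\mult_zB\le2d$, and \ref{ss-ld}(3) gives $\gamma\le2d\,b(t)$ for special $t$. Summing Step 3 over all $\mathfrak p$, we get
$$
2\delta(B)\le\sum_{\Lambda\in\mathcal D}(\Lambda\cdot B'+2d\,s_\Lambda)\le9d^8+2d^4+8d^3\le10d^8.
$$
\end{proof}

\subsection{Proofs of \ref{t-branch}, \ref{c-genus}, \ref{c-types}}

\begin{proof}[Proof of Theorem \ref{t-branch}]
Every component of $B$ is the image of a dicritical curve. So by Lemma \ref{l-orevkov}, $B$ is a union of at most $d$ polynomial curves. Now combine Proposition \ref{p-delta} with Lemma \ref{l-coordinates}.
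\end{proof}

\begin{proof}[Proof of Corollary \ref{c-genus}]
By Theorem \ref{t-branch} with $K_1=K$, we can assume $\deg B\le30d^8$. The inverse image of a general line is irreducible, by Bertini's theorem. Its smooth completion is a cover of $\PP^1$ of degree $d$ with at most $\deg B+1$ branch points. By the Hurwitz formula, its genus is at most $\frac12d\deg B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c-types}]
By semi-algebraic triviality \cite{Hardt}, the pairs $(\C^2,B)$ with $\deg B\le30d^8$ have finitely many homeomorphism types. The fundamental group of $\C^2\setminus B$ is finitely generated, so it has finitely many subgroups of index at most $d$. Such a subgroup determines the normal branched cover topologically.
\end{proof}

\section{\bf Keller maps of bounded algebraic degree}

In this section we first bound an equation of $Y_1$, and then show how to recognise the covers which come from a Keller map. We will use Nagata's theorem that the complement of a curve in a normal affine surface is affine \cite{Nagata}.

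\begin{lem}\label{l-equation}
Let $Y_1\to Z=\A^2$ be a finite morphism of degree $n$ from a normal surface, whose branch curve has degree at most $b$. Then $\C(Y_1)$ is generated over $\C(P,Q)$ by a root of an irreducible polynomial $\Phi\in\C[P,Q,T]$ which is monic of degree $n$ in $T$ and has total degree at most $n(b+1)$.
\end{lem}
\begin{proof}
Let $\pi\colon\widetilde Y\to\PP^2$ be a smooth projective model of the cover. By Koll\'ar's vanishing theorem \cite[Theorem 2.1]{Kollar}, $H^i(\pi_*\omega_{\widetilde Y}(k))=0$ for $i,k>0$. So $\pi_*\omega_{\widetilde Y}(3)$ is globally generated, by Castelnuovo--Mumford regularity. Write its sections as $\xi\omega$. The functions $\xi$ span $\C(Y_1)$ over $\C(P,Q)$, so a general one generates the extension.

Let $g$ be an equation of the branch curve. Along a horizontal divisor with ramification index $e$ we have $\ord\xi\ge1-e$. So $g\xi$ is regular on $Y_1$. Along a divisor over the line at infinity with ramification index $r$ we have $\ord\omega=-2r-1$. There $\ord\xi\ge-r$, so $\ord(g\xi)\ge-r(b+1)$. Hence the $k$-th elementary symmetric function of the conjugates of $g\xi$ is a polynomial of degree at most $k(b+1)$. We take $\Phi$ to be the minimal polynomial of $g\xi$.
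\end{proof}

For a dominant morphism $\phi\colon V\to C$ from a smooth surface to a smooth projective curve, let $m_c$ be the smallest multiplicity of a component of the fibre over $c\in C$. Put $m_c=\infty$ if the fibre is empty. The next lemma combines standard constructions with $\A^1$-fibrations, for which see \cite[Chapter 3]{Miyanishi}.

\begin{lem}\label{l-recognition}
A smooth affine surface $V$ admits an \'etale morphism $\A^2\to V$ if and only if neither of the following holds:
\begin{enumerate}
\item $V$ carries a non-zero logarithmic pluricanonical form;
\item there is a dominant morphism from $V$ to a smooth projective curve $C$ with
$$
\deg K_C+\sum_{c\in C}\Big(1-\frac1{m_c}\Big)\ge0.
$$
\end{enumerate}
\end{lem}
\begin{proof}
Suppose $\A^2\to V$ is \'etale. A form as in (1) would pull back to a non-zero logarithmic pluricanonical form on $\A^2$, and there is none. Given a dominant $V\to C$, its restriction to a general line of $\A^2$ extends to a map $\PP^1\to C$ of some degree $N\ge1$. So $C=\PP^1$. If $k$ points of $C$ have $m_c>1$, then counting their preimages with the Hurwitz formula gives
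$$
(k-2)N+2\le1+N\sum_{m_c>1}\frac1{m_c}.
$$
So $\sum(1-1/m_c)<2$, and (2) fails.

Conversely, suppose (1) and (2) fail. By the theorem of Fujita, Miyanishi and Sugie, a smooth affine surface of logarithmic Kodaira dimension $-\infty$ has a dominant morphism $\phi\colon V\to C$ with generic fibre $\A^1$. Moreover, the reduced fibres of $\phi$ are disjoint unions of affine lines \cite[Chapter 3, \S1]{Miyanishi}. Since (2) fails, $C=\PP^1$ and $\sum(1-1/m_c)<2$. Let $V'$ be obtained from $V$ by keeping, in each non-empty fibre, just one component of multiplicity $m_c$.

There is a dominant morphism $\tau\colon\A^1\to\phi(V)$ with ramification index $m_c$ at every point over $c$. Indeed, if at most two points have $m_c>1$, place them among $0,\infty$ so that $m_0$ is finite, and take $\tau(t)=t^{m_0}$. Otherwise there are three such points, and their multiplicities form a Platonic triple. In that case restrict the corresponding Galois cover $\PP^1\to\PP^1$ to the complement of a point.

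Let $V''$ be the normalisation of the base change of $V'$ by $\tau$. Locally along the fibre over $c$, the map $\phi$ is the $m_c$-th power of a coordinate. So $V''\to V'$ is \'etale and $V''\to\A^1$ is smooth and surjective. Its fibres are finite \'etale covers of $\A^1$, hence disjoint unions of affine lines. Keep one line in each fibre. The result is an affine surface, smooth over $\A^1$, whose generic fibre and closed fibres are all $\A^1$. By \cite[Theorem 1]{KaMi} it is an $\A^1$-bundle over $\A^1$, so it is isomorphic to $\A^2$.
\end{proof}

\subsection{The procedure}\label{ss-procedure}
Fix $d\ge2$. Let $\mathcal T$ be the set of irreducible $\Phi\in\C[P,Q,T]$ which are monic in $T$, with $2\le\deg_T\Phi\le d$ and total degree at most $d(30d^8+1)$. For $\Phi\in\mathcal T$, let $Y_\Phi$ be the normalisation of the surface $\Phi=0$. Let $V_\Phi\subset Y_\Phi$ be the locus where $Y_\Phi\to Z$ is \'etale. By purity its complement is a curve, so $V_\Phi$ is a smooth affine surface. For each natural number $N$ define two subsets of $\mathcal T$.

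\begin{itemize}
\item $\mathcal A_N$ consists of those $\Phi$ for which there are a Keller map $(P',Q')$ of algebraic degree at most $N$ and a polynomial $T'\in\C[x,y]$ with $\Phi(P',Q',T')=0$. As $\Phi$ is monic, necessarily $\deg T'\le N\deg\Phi$.

\item $\mathcal B_N$ consists of those $\Phi$ for which $V_\Phi$ satisfies (1) or (2) of Lemma \ref{l-recognition} with a witness of size at most $N$.
\end{itemize}

A witness consists of equations for $Y_\Phi$ and its map to the surface $\Phi=0$, together with the following data. In case (1), it includes a smooth completion of $V_\Phi$ with simple normal crossing boundary, and a non-zero logarithmic pluricanonical form on it. In case (2), it includes the curve, the morphism, and a finite list of points with their multiplicities, which suffices for the inequality. The size is at most $N$ if these objects are given by at most $N$ polynomials of degree at most $N$ in at most $N$ variables, and all the integers involved are at most $N$.

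For data of bounded size, the conditions used here (irreducibility, normality, finiteness, birationality, smoothness, orders of vanishing) can be effectively expressed by first order formulas in the coefficients, by elimination theory \cite{Seidenberg}. So $\mathcal T,\mathcal A_N,\mathcal B_N$ are constructible sets over $\Q$ which can be computed from $d$ and $N$.

\emph{The procedure tests, for $N=1,2,\dots$, whether $\mathcal T=\mathcal A_N\cup\mathcal B_N$. It outputs the first $N$ for which this holds, denoted $D(d)$.}

\begin{proof}[Proof of Theorem \ref{t-companion}]
We first note that $\Phi$ lies in some $\mathcal A_N$ if and only if there is an \'etale morphism $\A^2\to V_\Phi$. Such a morphism clearly gives polynomials $P',Q',T'$. Conversely, $P',Q',T'$ give a dominant quasi-finite morphism $\A^2\to Y_\Phi$. If its image met a ramification curve, then by going down some curve in $\A^2$ would be ramified over $Z$. This is impossible as $(P',Q')$ is \'etale. So the morphism lands in $V_\Phi$, and it is \'etale.

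By Lemma \ref{l-recognition}, $\mathcal T$ is therefore the disjoint union of $\bigcup\mathcal A_N$ and $\bigcup\mathcal B_N$. Since $\C$ is uncountable, an increasing sequence of constructible sets which covers $\mathcal T$ stabilises. So the procedure terminates.

Now let $F$ and $Y_1$ be as in the theorem. Compose $F$ with the automorphism $\psi$ given by Theorem \ref{t-branch}. By Lemma \ref{l-equation}, $Y_1=Y_\Phi$ for some $\Phi\in\mathcal T$. The root of $\Phi$ lies in $K$ and is integral over $\C[P,Q]$, so it belongs to $\C[x,y]$. Thus $\Phi$ lies in some $\mathcal A_N$, and hence in no $\mathcal B_N$. It follows that $\Phi\in\mathcal A_{D(d)}$. This gives the required \'etale morphism $\A^2\to Y_1$. The resulting Keller map is not invertible, since its topological degree is a multiple of $\deg_T\Phi\ge2$.
\end{proof}

\subsection{The algorithm}\label{ss-algorithm}
Given $d$, compute $D(d)$ and test whether $\mathcal A_{D(d)}$ is empty. If it is empty, report that the conjecture holds in topological degree at most $d$. Otherwise, find a solution $(\Phi,P',Q',T')$ with algebraic coefficients, and output $(P',Q')$.

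\begin{proof}[Proof of Corollary \ref{c-algorithm}]
By the proof of Theorem \ref{t-companion}, a Keller map of topological degree between $2$ and $d$ gives an element of $\mathcal A_{D(d)}$, and every element of $\mathcal A_{D(d)}$ gives a non-invertible Keller map. Keller maps of topological degree $1$ are automorphisms \cite{Keller}.
\end{proof}

\section{\bf Further remarks}

\begin{rem}
The restriction to a minimal field is natural. If $F$ is a Keller map of topological degree $d\ge2$, then $F\circ\chi\circ F$ is a Keller map of topological degree $d^2$ for every automorphism $\chi$, however complicated. In the proof, minimality is used only in Step 3 of \ref{p-close}.
\end{rem}

\begin{rem}
The map produced by Theorem \ref{t-companion} may have a different topological degree from $F$. So if the algorithm outputs a counterexample, then that counterexample need not have topological degree at most $d$.
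\end{rem}

\begin{rem}
We have not tried to optimise the bound $30d^8$. We do not obtain a closed formula for $D(d)$, and the algorithm is far from practical.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Abhyankar} S.~S.~Abhyankar, \emph{Lectures on expansion techniques in algebraic geometry}. Tata Institute of Fundamental Research, 1977.

\bibitem{Borisov} A.~Borisov, \emph{Frameworks for two-dimensional Keller maps}. Electron. J. Combin. \textbf{27} (2020).

\bibitem{Campbell} L.~A.~Campbell, \emph{A condition for a polynomial map to be invertible}. Math. Ann. \textbf{205} (1973).

\bibitem{Domrina} A.~V.~Domrina, \emph{On four-sheeted polynomial mappings of $\C^2$. II. The general case}. Izv. Math. \textbf{64} (2000).

\bibitem{DO} A.~V.~Domrina, S.~Yu.~Orevkov, \emph{On four-sheeted polynomial mappings of $\C^2$. I. The case of an irreducible ramification curve}. Math. Notes \textbf{64} (1998).

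\bibitem{Hardt} R.~Hardt, \emph{Semi-algebraic local-triviality in semi-algebraic mappings}. Amer. J. Math. \textbf{102} (1980).

\bibitem{KaMi} T.~Kambayashi, M.~Miyanishi, \emph{On flat fibrations by the affine line}. Illinois J. Math. \textbf{22} (1978).

\bibitem{Keller} O.-H.~Keller, \emph{Ganze Cremona-Transformationen}. Monatsh. Math. Phys. \textbf{47} (1939).

\bibitem{Kollar} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}. Ann. of Math. \textbf{123} (1986).

\bibitem{KM} J.~Koll\'ar, S.~Mori, \emph{Birational geometry of algebraic varieties}. Cambridge University Press, 1998.

\bibitem{Kulikov} Vik.~S.~Kulikov, \emph{On Chisini's conjecture}. Izv. Math. \textbf{63} (1999).

\bibitem{Miyanishi} M.~Miyanishi, \emph{Open algebraic surfaces}. CRM Monograph Series 12, American Mathematical Society, 2001.

\bibitem{Moh} T.~T.~Moh, \emph{On the Jacobian conjecture and the configurations of roots}. J. Reine Angew. Math. \textbf{340} (1983).

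\bibitem{Nagata} M.~Nagata, \emph{Lectures on the fourteenth problem of Hilbert}. Tata Institute of Fundamental Research, 1965.

\bibitem{Nori} M.~V.~Nori, \emph{Zariski's conjecture and related problems}. Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem{Orevkov} S.~Yu.~Orevkov, \emph{On three-sheeted polynomial mappings of $\C^2$}. Math. USSR-Izv. \textbf{29} (1987).

\bibitem{Seidenberg} A.~Seidenberg, \emph{Constructions in algebra}. Trans. Amer. Math. Soc. \textbf{197} (1974).

\bibitem{Zoladek} H.~\.Zo\l\k{a}dek, \emph{An application of Newton--Puiseux charts to the Jacobian problem}. Topology \textbf{47} (2008).

\end{thebibliography}

\end{document}
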